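\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cyl}{Cyl}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

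\title[The framing obstruction to pseudoisotopy]{The framing obstruction to pseudoisotopy in dimensions 3 and 4}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57R52, 57K41, 19J10}

\begin{document}

\begin{abstract}
The second obstruction to pseudoisotopy has a $\pi_2$ component and a $\ZZ_2$ component, the framing obstruction. We use $Sp(2)$ instantons to show that the framing obstruction vanishes for every smooth pseudoisotopy of a handlebody, of a connected sum of copies of $S^1\times S^2$, or of a surface times a circle. In dimension 4 we show that the second obstruction is not onto for $S^1\times D^3$ or $S^1\times S^3$, answering a question of Igusa. Since the missing values are realized topologically, we obtain infinitely many homeomorphisms of $S^1\times S^3$ which are pseudoisotopic to the identity but not isotopic to diffeomorphisms, and locally flat 3-balls in $S^1\times D^3$ which cannot be smoothed.
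\end{abstract}

\maketitle

\section*{Introduction}

Let $\cC(M)$ be the group of pseudoisotopies of a compact manifold $M$, that is, of diffeomorphisms of $M\times I$ fixing $M\times 0\cup\partial M\times I$. Let $\cP(M)$ be its stabilization. Hatcher and Wagoner \cite{HW}, with a correction by Igusa \cite{I1}, described $\pi_0\cP(M)$ by an exact sequence
\begin{equation}\label{eq: HW}
Wh_1^+(\pi_1M;\ZZ_2\oplus\pi_2M)\to\pi_0\cP(M)\to Wh_2(\pi_1M)\to0 .
\end{equation}
Much recent work asks which of these stable classes come from $\cC(M)$ when $M$ has dimension 3 or 4.

For the $\pi_2M$ component there are many constructions, by Singh \cite{S} and Igusa \cite{I2} in dimension 4 and by Igusa \cite{I3} in dimension 3. See also \cite{FGHK}. The $\ZZ_2$ component is the \emph{framing obstruction}. It lies in the $\ZZ_2$ vector space with one basis element $\eta[\gamma]$ for each nontrivial conjugacy class $\gamma$. For the solid torus and the 3-torus it is the only stable invariant. It is set aside in \cite{I3}. In dimension 4 it is realized if $M$ contains a sphere of odd self-intersection \cite{S,I2}, after adding one copy of $S^2\times S^2$ \cite{S}, and by homeomorphisms if $\pi_1M$ is good \cite{Kw,GN}. Whether it is always realized by diffeomorphisms is raised as an open question in \cite{I2}.

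We show that there is a smooth obstruction to realizing it. All manifolds in this paper are orientable.

\begin{customthm}{A}\label{thm A}
Let $M$ be a $3$-dimensional handlebody, a connected sum of copies of $S^1\times S^2$, or the product of a closed surface with $I$ or $S^1$. Then every smooth pseudoisotopy of $M$ has zero framing obstruction. In particular, if $M$ is aspherical, the map $\pi_0\cC(M)\to\pi_0\cP(M)$ is zero.
\end{customthm}

For the solid torus, both the source \cite{BG} and the target of this map are infinitely generated.

To prove this we first express the framing obstruction by fixed point indices $T_k\in\pi_2^s=\ZZ_2$, $k\neq0$. For a bundle $E$ over the circle with fiber $S^1\times S^3$, the index $T_k$ is a linking number of the diagonal with its $k$th translate in the infinite cyclic cover. The main step, Theorem \ref{thm: main}, is that $T_k=0$ when the bundle is smooth.

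Consider the $Sp(1)$ instantons of charge one on the $n$-fold covers of the fibers, with trivial holonomy around a generating circle. Modulo deck transformations they form a spin 6-manifold $W_n$ with boundary $E$. The base point bundle over $W_n$ has a mod 2 index $i_n$. A calculation in $KO$-theory gives
\[
i_n=\beta+T_n+T_{2n}+T_{3n}+\cdots
\]
with $\beta$ independent of $n$. Next we regard $W_n$ as the reducible locus in a moduli space of $Sp(2)$ instantons. The irreducible ones form a spin 3-manifold which ends on a surface in $W_n$. So this surface has Arf invariant zero, and the index theorem then gives $i_n=i_1$. The two formulas together force every $T_k$ to vanish.

This also answers the question in dimension 4.

\begin{customthm}{B}\label{thm B}
Let $V$ be $S^1\times D^3$ or $S^1\times S^3$ and let $t$ generate $\pi_1V$. The second obstruction of every smooth pseudoisotopy of $V$ is invariant under $t\mapsto t^{-1}$. In particular, none of the generators $\eta[t^k]$ is realized.
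\end{customthm}

Comparing with the topological realization theorem of Galvin and Nonino \cite{GN} we get the following.

\begin{customthm}{C}\label{thm C}
There is a homomorphism $T:\pi_0\Homeo_\partial(S^1\times D^3)\to\bigoplus_{k\neq0}\ZZ_2$ which vanishes on diffeomorphisms and takes infinitely many values on homeomorphisms pseudoisotopic to the identity. If $T(f)\neq0$ then:
\begin{enumerate}
\item The extension of $f$ by the identity to $S^1\times S^3$ is not isotopic to a diffeomorphism for any smooth structure on $S^1\times S^3$.
\item The locally flat ball $f(pt\times D^3)$ is not ambient isotopic in $S^1\times D^3$, rel boundary, to a smooth ball.
\end{enumerate}
\end{customthm}

The usual obstructions to smoothing a homeomorphism of a closed 4-manifold are its action on $H_2$ (see the survey \cite{Ko}) and the Casson--Sullivan invariant \cite{Ga}. Neither sees a homeomorphism which is pseudoisotopic to the identity.

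Several of the ingredients come from elsewhere. The index $T_k$ is a family version of the trace of Geoghegan and Nicas \cite{GeN}; compare Goodwillie \cite{Go}. That the diagonal sees the trace of Whitehead torsion is an idea found in \cite{NS,KP}. The use of charge one instantons as a null-bordism is due to Donaldson \cite{D1}, and the way in which irreducible solutions branch off from reducible ones is familiar from the $SU(3)$ Casson invariant \cite{BH}. Our method needs embeddings of covers of $M$ in $S^1\times D^3$. We do not know whether Theorem \ref{thm A} holds for all 3-manifolds.

Section 1 defines the fixed point invariant and Section 2 evaluates it on lens-shaped models. Section 3 writes it as a linking number. Section 4 proves the first formula for $i_n$. Section 5 constructs the moduli spaces and Section 6 proves the second formula. Theorems \ref{thm A}, \ref{thm B} and \ref{thm C} are deduced in Section 7.

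\section{The fixed point invariant}

Throughout, $B$ is the circle. A \emph{family} is a compact fiberwise ENR over $B$. Our families are bundles of compact manifolds and spaces obtained from these by attaching cells or mapping cylinders along fiberwise maps. We use Dold's index for fiberwise maps and its standard properties: localization, additivity, homotopy invariance, commutativity and naturality in the base \cite{Do,CJ}.

Let $L\subset K$ be families such that the inclusion is a fiber homotopy equivalence, and suppose we are given a map from $K$ to the classifying space of a group $\pi$. Choose a fiberwise strong deformation retraction $R_\tau$ of $K$ onto $L$, with $R_0=id$. If $R_\tau(x)=x$, the track of $x$ up to time $\tau$ is a loop. We call its conjugacy class in $\pi$ the \emph{class} of the fixed point $(x,\tau)$. Only finitely many classes occur. The fixed points of a given class $c\ne1$ form a compact subset of $(K-L)\times(0,1)$ which is open in the set of all fixed points. So they have an index in the compactly supported stable cohomotopy of the annulus $B\times(0,1)$. Placing the annulus in the plane we obtain
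\[
T_c(K,L)\in\pi_2^s=\ZZ_2 .
\]
When $\pi=\langle t\rangle$ is infinite cyclic we write $T_k$ for $T_{t^k}$.

If $K$ is a smooth bundle with vertical tangent bundle $T^v$ and the fixed points are cut out transversely, they form a surface $Z$ with
\begin{equation}\label{eq: framing}
TZ\oplus T^v\cong T^v\oplus TB\oplus\RR .
\end{equation}
Then $T_c$ is the Arf invariant of $Z$, where $B$ has the bounding framing.

\begin{lem}\label{lem: formal}
The index $T_c(K,L)$ is independent of $R$ and has the following properties.
\begin{enumerate}
\item It is unchanged by a deformation of the pair over $B\times I$, for example by a homotopy of an attaching map. It is zero for constant families and it is additive under composition of monodromies.
\item $T_c(K,L')=T_c(K,L)+T_c(L,L')$ for $L'\subset L\subset K$.
\item $T_c(K\cup_LA,A)=T_c(K,L)$ for any fiberwise map $L\to A$ compatible with the reference maps.
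\item It is zero for a mapping cylinder relative to its target.
\end{enumerate}
\end{lem}

\begin{proof}
Any two choices of $R$ are homotopic through such choices. The index is defined and natural over any finite complex in place of $B$. Taking a cylinder, a point and a wedge of circles gives (1). For (2), run one deformation after the other. The second stage has image in $L$, so by commutativity its index can be computed in $L$. In (3) the two deformations agree near their fixed points of class $c$. In (4) the standard deformation has no such fixed points.
\end{proof}

For a fiber homotopy equivalence $a:K\to K'$ put $T_c(a)=T_c(\Cyl(a),K)$. As with Whitehead torsion, Lemma \ref{lem: formal} implies that $T_c(a)$ depends only on the homotopy class of $a$ and equals $T_c(K',K)$ for an inclusion. It also gives $T_c(a'a)=T_c(a')+T_c(a)$: slide the end of $\Cyl(a)$ along $\Cyl(a')$.

\begin{lem}\label{lem: T(E)}
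Let $V$ be $S^1\times D^m$ or $S^1\times S^3$ and let $a:E\to B\times V$ be a fiber homotopy equivalence preserving a chosen generator $t$ of the fundamental group of the fiber. Then $T_k(E):=T_k(a)$ does not depend on $a$.
\end{lem}

\begin{proof}
Two choices differ by a self-equivalence of $B\times V$. After composition with a family of rotations of $S^1$, this is homotopic to a fiber homotopy equivalence over $B\times S^1$. Its mapping cylinder deforms to the source over $B\times S^1$, so all fixed points have trivial class.
\end{proof}

We write $T_k(f)$ when $E$ is the mapping torus of a homeomorphism $f$.

Suppose that $E=N\cup K$ is a bundle of closed 4-manifolds, where $N=B\times S^1\times D^3$ and the fibers of the complement $K$ are homotopy equivalent to $S^1$. Collapsing $K$ to $B\times S^1$ is a fiber homotopy equivalence $E\to B\times S^1\times S^3$. Its mapping cylinder deforms over $B\times S^1$ to $E\cup\Cyl(K\to B\times S^1)$. Therefore
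\begin{equation}\label{eq: closed}
T_k(E)=T_k(K)=T_k(K,\Gamma')
\end{equation}
where $\Gamma'\subset K$ is any constant family of generating circles.

\section{Lens-shaped models}

For a smooth or topological pseudoisotopy $g$ of $M$, let $T_c(g)$ be the index of its mapping torus relative to $B\times M\times0$. This is a homomorphism. By Lemma \ref{lem: formal} it is natural for codimension zero embeddings, where we add the indices of classes which become conjugate.

It is also unchanged by suspension. Indeed, the suspension of $g$ acts by $g$ along each radius of a half disk and by the identity elsewhere \cite[\S4]{I3}. Its mapping torus deforms to that of one radius by shrinking the angle, and all fixed points of this deformation have trivial class. So $T_c$ is defined on $\pi_0\cP(M)$.

We recall the lens-shaped model for $\eta[t]$ on $M=S^1\times D^m$ with $m$ large \cite{HW}, \cite[\S1.3]{I2}. Two canceling handles of indices $i,i+1$ are created. The attaching sphere of the second is moved so that its trace meets the belt sphere of the first in one extra circle, with group element $t$ and nontrivial framing. Then the handles are canceled. If we keep the handles instead, we get a fiberwise handle decomposition of the mapping torus. By the Pontryagin--Thom construction, its loop of attaching maps represents
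\[
t\eta\in\pi_{i+1}(S^1\vee S^i)=\ZZ_2[t,t^{-1}]\eta
\]
up to a multiple of $\eta$, which can be removed by rotating the cell. For any $M$, the element $\eta[\gamma]$ is the image of $\eta[t]$ under an embedding representing $\gamma$.

\begin{prop}\label{prop: lens}
$T_1(\eta[t])\neq0$ and $T_k(\eta[t])=0$ for $k<0$.
\end{prop}

\begin{proof}
Deform the attaching maps so that they factor through the cores. By Lemma \ref{lem: formal} we can then replace the handlebodies by the complexes $K_b=S^1\vee S^i\cup e^{i+1}$, and we can use any loop of attaching maps in the class $t\eta$. We take $K_b$ to be the mapping torus of $u_b:S^i\to S^i$, where $u_b$ is a loop of based null-homotopic maps representing $\eta$.

Choose $u_b$ to be constant outside a small ball $D$ away from the base point, with transverse fixed set. The fixed points in $D$ form a framed 1-manifold $C\subset B\times D$. A straight line homotopy compares $C$ with the preimage of the center of $D$, so $C$ represents $\eta$. By shrinking $u_b(x)-x$ near $C$ we can assume that there $u_b$ is the time one map of a small vector field $v_b$ with zero set $C$.

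Let $\psi_\tau$ be the suspension semiflow on $K_b$ and let $R_s$ be a strong deformation retraction onto $S^1$. Consider $\psi_\tau R_s$ on the rectangle $0\le\tau\le\tau_0$, $0\le s\le1$, with $\tau_0$ large. For $k\le1$, $k\neq0$, the side $\tau=\tau_0$ has no fixed points of class $t^k$. The side $s=1$ has image in the constant family $S^1$ and contributes zero. So $T_k$, which is the index of the side $\tau=0$, is the index of the fixed points of $\psi_\tau$ in class $t^k$.

For $k<0$ there are none. For $k=1$ they occur at $\tau=1$ and consist of the base circle and $C\times S^1$. A neighborhood of the base circle is mapped into a constant subfamily, so it contributes zero. Near $C\times S^1$ the family is an open subset of $B\times D\times S^1$ and $\psi$ is the flow of $v_b+\partial/\partial\theta$. So the framing \eqref{eq: framing} is the product of the framing of $C$ with the Lie framing of $S^1$. The index is $\eta^2\neq0$.
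\end{proof}

\begin{cor}\label{cor: detect}
Let $M$ be one of the manifolds in Theorem \ref{thm A} or \ref{thm B}. An element of $\pi_0\cP(M)$ has zero framing obstruction if and only if all $T_c$ vanish on it.
\end{cor}

\begin{proof}
For these groups $Wh_2(\pi_1M)=0$ \cite{W2}. So every element comes from the left hand term of \eqref{eq: HW}. The $\pi_2M$ component does not contribute to $T_c$, since it dies when a stabilization of $M$ is embedded in an aspherical manifold with the same fundamental group. Suppose the $\ZZ_2$ component is a nonempty sum of distinct terms $\eta[\gamma]$. Give the aspherical model of $\pi_1M$ a metric of nonpositive curvature and let $c$ be a class of shortest length in the sum. By Proposition \ref{prop: lens}, $\eta[\gamma]$ contributes only to the classes $\gamma^j$ with $j\ge1$, and it does contribute to $\gamma$. So $T_c\neq0$.
\end{proof}

\section{Linking the diagonal with its translates}\label{sec: diagonal}

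In Sections 3 to 6, $p:E\to B$ is a smooth bundle of closed 4-manifolds $X$ which is fiber homotopy equivalent to $B\times S^1\times S^3$. Then $E$ is spin. So the monodromy can be taken to be the identity near a tubular neighborhood of a generating circle, and $E=N\cup K$ as in \eqref{eq: closed}. Write the collapsing map as
\[
(p,\theta,h):E\to B\times\RR/\ZZ\times Sp(1),
\]
with $\theta$ smooth and equal to the circle coordinate near $N$. Let $\Gamma=B\times S^1\times0$ be the core of $N$. Let $\widetilde E$ be the infinite cyclic cover on which $\theta$ lifts to $\widetilde\theta:\widetilde E\to\RR$, with deck transformation $t$. In each fiber, $\Gamma(u)$ denotes the point of $\widetilde\Gamma$ with $\widetilde\theta=u$.

The product framing of $N$ gives a spin structure on $T^v|N$ which extends uniquely to $E$. Let $S^\pm$ be its spinor bundles. These are quaternionic line bundles. We give $E$ the sum of this spin structure and the bounding one on $B$.

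We write $\int_Y$ for integration in $KO$-theory over a spin manifold $Y$, and we identify $KSp$ with $KO^4$. A class in $KSp(Y,\partial Y)$ with $\dim Y=6$, or in $KO(Y,\partial Y)$ with $\dim Y=10$, has an integral in $KO_2=\ZZ_2$. Call a class in $KSp$ \emph{real} if it is $\HH\otimes v$ with $v\in KO$. Since $KO_6=0$,
\begin{equation}\label{eq: real}
\text{the integral of a real class over a spin 6-manifold is zero.}
\end{equation}

Let $Q=(\widetilde E\times_B\widetilde E)/\ZZ$ with $\ZZ$ acting diagonally. This is a spin 9-manifold. We regard it as a bundle over $E$ by the first projection, and it is properly fiber homotopy equivalent to $E\times\RR\times S^3$. Put $t(x,y)=(x,ty)$ and $\delta(x,y)=\widetilde\theta(y)-\widetilde\theta(x)$. The \emph{wall} $S=\{-\frac18\le\delta\le\frac38\}$ is compact and disjoint from its translates. It contains three copies of $E$:
\[
\Delta=\{y=x\},\qquad\Delta'=\{y\in\widetilde\Gamma,\ \delta=0\},\qquad\Delta''=\{x\in\widetilde\Gamma,\ \delta=\tfrac14\}.
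\]

\begin{lem}\label{lem: S+}
The bundle $S^+$ is trivial.
\end{lem}

\begin{proof}
The group $H^4(E)$ is free and dual to $H^1(E)$. So $p_1(E)=0$ by the homotopy invariance of signatures in codimension one \cite{N}. The Euler class of $T^v$ is zero since $\Delta$ is homotopic to $t\Delta$ and disjoint from it. Hence $c_2(S^+)=0$ and $S^+$ is pulled back from the top cell. The remaining obstruction in $\pi_5BSp(1)=\pi_5BSp=\ZZ_2$ is $\int_ES^+$. By the index theorem for real families \cite{AS}, this is $w_1$ of the index bundle over $B$ of
\[
\cD=d^*+d^+:\Omega^1(X)\to\Omega^0(X)\oplus\Omega^+(X).
\]
That bundle is $H^1(X)-H^0(X)$, which is trivial.
\end{proof}

Fix a trivialization $S^+=\HH$, standard on $N$. Then $T^v=S^-$ is a quaternionic line bundle. So the sections $\Delta,\Delta'$ of $Q\to E$ define, by the Pontryagin--Thom construction, quaternionic line bundles $L_\Delta,L_0$ on $Q$ which are trivialized outside the wall. On $\{y\in\widetilde\Gamma\}=E\times\RR$, the bundle $L_0$ is trivial rel infinity, and $L_\Delta$ has clutching function $h$ if we orient $Sp(1)$ suitably. Let $L_1$ be obtained from $L_\Delta$ by cutting along $\delta=\frac14$ and regluing by $h(x)^{-1}$. Then
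\[
c=L_1-L_0\in KSp(Q,Q-S)
\]
is Poincar\'e dual to the spin cycle $\Delta-\Delta'-\Delta''$.

\begin{lem}\label{lem: c=0}
The class $c$ is zero in $KSp$ of $Q$ with compact supports.
\end{lem}

\begin{proof}
By the K\"unneth formula it is enough to check this after restriction to $E\times\RR$ and after integration over the fiber of $Q\to E$. The restriction is zero by construction. The sections $\Delta,\Delta'$ both integrate to $1$. The integral of $\Delta''$ is a multiple of the pullback of
\[
(p,\theta)_!(1)\in KO^{-3}(B\times S^1)=\ZZ^2 .
\]
This is given by $\widehat A$-genera of hypersurfaces in $E$, which vanish since $p_1(E)=0$.
\end{proof}

So, for $k\ne0$, there is a linking number $\lk(c,t^kc)\in KO_2$. It is the intersection of $t^kc$ with any null-homology of $c$ in $KO$-homology.

\begin{prop}\label{prop: link}
$\lk(c,t^kc)=T_k(E)$.
\end{prop}

\begin{proof}
Let $\Gamma'$ be a parallel copy of $\Gamma$ just inside $K$. We can slide $\Gamma$ to $\Gamma'$ in the definition of $\Delta'$ or $\Delta''$ without leaving the wall. So we can compute $\lk(c_1,t^kc_2)$ instead, where
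\[
c_1=\Delta-\Delta'(\Gamma')-\Delta''(\Gamma),\qquad c_2=\Delta-\Delta'(\Gamma)-\Delta''(\Gamma').
\]
Choose a strong deformation retraction $R_\tau$ of $K$ onto $\Gamma'$ such that $\theta R_1=\theta$ and $R_\tau(K)$ is in the interior of $K$ for $\tau>0$. The graph $C=\{(x,\widetilde R_\tau x)\}$ of its lift is a spin bordism between the parts of $\Delta$ and $\Delta'(\Gamma')$ lying over $K$. It misses $t^k\Delta'(\Gamma)$ since $R_\tau x\in K$. It misses $t^k\Delta''(\Gamma')$ since $R_\tau$ fixes $\Gamma'$. It meets $t^k\Delta$ in the fixed points of class $t^k$, with the spin structure given by \eqref{eq: framing}. Thus $C\cdot t^kc_2=T_k(K,\Gamma')=T_k(E)$.

It remains to show that $c_3=c_1-\partial C$ has linking number zero with $t^kc_2$. The cycle $c_3$ lies in $Q_N=\{x\in\widetilde N\}$. Since $Q_N\simeq B\times S^1\times S^3$ is a homotopy retract of $Q$, the cycle bounds in $Q_N$. The part of $t^kc_2$ in $Q_N$ is the relative cycle $t^k(\Delta-\Delta'(\Gamma))$. It bounds, rel $\partial Q_N$, the chain obtained by moving $y$ radially to the core of $N$. This chain lies in $\{y\in\widetilde N,\ \delta=k\}$. But every point of $c_3$ is either in the wall or has $y$ in the interior of $\widetilde K$. So the chain misses $c_3$.
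\end{proof}

\section{Fillings}

Let $n\ge1$ and $Q_n=Q/t^n$. The translates of $L_0$ and $L_1$ by powers of $t^n$ have disjoint supports, so they combine to give line bundles $L_0^{(n)},L_1^{(n)}$ on $Q_n$.

Let $W$ be a compact spin 6-manifold with spin boundary $E$, and let $(p,\mu):W\to B\times\RR/\ZZ$ extend $(p,\theta)$. Define $\cX_n$ to be the space of triples $(w,m,y)$, where $m\in\RR$ lifts $\mu(w)$ and $y\in\widetilde E$ lies over $p(w)$, modulo
\[
(w,m,y)\sim(w,m+1,ty)\sim(w,m,t^ny).
\]
This is a bundle over $W$ whose fiber is the $n$-fold cover $X_n$ of $X$, and $\partial\cX_n=Q_n$. The functions $\widetilde\theta(y)-m$ and $h(y)$ give a fiber homotopy equivalence
\begin{equation}\label{eq: product}
\cX_n\simeq W\times\RR/n\ZZ\times S^3 .
\end{equation}
The points with $y\in\widetilde\Gamma$ form a trivial circle bundle $W\times\Gamma_n$. It has sections $s$ and $s'$ given by $y=\Gamma(m)$ and $y=\Gamma(m-\frac14)$.

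\begin{defn}
A \emph{filling of level $n$} is such a manifold $W$ together with a quaternionic line bundle $L$ on $\cX_n$ which extends $L_1^{(n)}$, has $c_2=1$ on each fiber, and whose restriction to $W\times\Gamma_n$ is pulled back from $W$. The \emph{base point bundle} $P=s'^*L$ is trivialized over $\partial W$. The \emph{index} of the filling is
\[
i(W,L)=\int_W(P-\HH)\in\ZZ_2 .
\]
\end{defn}

\begin{thm}\label{thm: filling}
There is a constant $\beta\in\ZZ_2$, independent of $n$, such that every filling of level $n$ has index $\beta+\sum_{j\ge1}T_{nj}(E)$.
\end{thm}

We use the second symplectic Pontryagin class $\kappa\in KO(BSp)$ of Conner and Floyd \cite{CF}. Its leading term is the Chern class $c_4$, and
\begin{equation}\label{eq: Whitney}
\kappa(a+b)=\kappa(a)+\kappa(b)+ab
\end{equation}
for classes $a,b\in KSp$ of rank zero. It vanishes on $BSp(1)$. Since $KO^*(BSp)\to KO^*(BSp(1))$ is onto, it lifts uniquely to $KO(BSp,BSp(1))$. Equation \eqref{eq: Whitney} holds in the relative group when $b$ is a relative class and $a$ is either a relative class or the class of a line bundle, because in the universal examples the relative group injects into the absolute one.

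By Lemma \ref{lem: c=0} there is a compactly supported homotopy $a:Q\times I\to BSp$ from $L_1$ to $L_0$. Fix it and put $\beta=\int_{Q\times I}\kappa(a)$. The sum of the translates $t^{nj}a$, $j\in\ZZ$, is a homotopy $a^{(n)}$ on $Q_n$ from $L_1^{(n)}$ to $L_0^{(n)}$.

\begin{lem}\label{lem: transfer}
$\int_{Q_n\times I}\kappa(a^{(n)})=\beta+\sum_{j\ge1}T_{nj}(E)$.
\end{lem}

\begin{proof}
Let $q:Q\to Q_n$ be the covering. We claim that, relative to the ends,
\[
\kappa(a^{(n)})=q_!\Big(\kappa(a)+\sum_{j\ge1}a\cdot t^{nj}a\Big).
\]
Let $\Pi$ be the weak product of copies of $BSp$ indexed by $\ZZ$ and let $\Pi_1\subset\Pi$ be the wedge of the copies of $BSp(1)$. Let $(\cU,\cU_1)$ be the mapping torus of the shift on this pair. The translates of $a$ define a map $Q_n\times(I,\partial I)\to(\cU,\cU_1)$, and both sides of the claim are pulled back from classes on $(\cU,\cU_1)$. The homology of $(\Pi,\Pi_1)$ is free over the group ring of the shift and lies in degrees $8,12,\dots$. So the homology of $(\cU,\cU_1)$ is free abelian in the same degrees and $H^8(\cU,\cU_1)$ injects into $H^8(\Pi)$. There the leading terms of the two classes agree, by the Whitney formula for $c_4$. Their difference has filtration at least 12 and vanishes on our 10-manifold. This proves the claim.

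Now let $k\neq0$. Reparametrize so that the homotopy $a$ ends before $t^ka$ begins. Regarding $a$ as a null-homology of $c$ we get
\[
\int_{Q\times I}a\cdot t^ka=a\cdot t^k(\Delta-\Delta'')+t^ka\cdot\Delta' .
\]
For $j\neq0$ we have $a\cdot t^j\Delta'=0$, since $t^j\Delta'$ slides along $\widetilde\Gamma$ to infinity without crossing the wall. So the right hand side is $\lk(c,t^kc)$, which is $T_k(E)$ by Proposition \ref{prop: link}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: filling}]
Attach a collar $E\times I$ to $W$ and extend $L$ over $Q_n\times I$ by $a^{(n)}$. We get a stable bundle $\widehat L$ on $\cX_n$ which is $L_0^{(n)}$ on the boundary. Since $L$ is a line bundle, the relative class $\kappa(\widehat L)$ is supported in the collar and its integral is given by Lemma \ref{lem: transfer}. As an absolute class it is zero. We now compute it in a second way.

Let $x,y$ be the generators of $\widetilde{KO}{}^1(\RR/n\ZZ)$ and $\widetilde{KO}{}^3(S^3)$, pulled back by \eqref{eq: product}. Then $y$ is dual to $W\times\Gamma_n$ and $xy$ is dual to the section $s$. Twist the fiberwise spin structure by the generator of $H^1(\RR/n\ZZ;\ZZ_2)$, so that $\Gamma_n$ bounds. This changes nothing along $s$ or on the cover $Q$. Integration $\pi_!$ over the fiber now satisfies
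\[
\pi_!(y)=0,\qquad\pi_!(xy)=1 .
\]
The Pontryagin--Thom line bundle of $s$ extends $L_0^{(n)}$ and has reduced class $xy$. So $\widehat L$ is the sum of this bundle and a relative class
\[
z=z_0+z_1x+z_3y+z_4xy,\qquad z_j\in KO^{4-j}(W,\partial W).
\]
The class $z_4$ has rank zero since $c_2(L)=1$ on the fibers. The condition on $W\times\Gamma_n$ says that $z_1$ is zero as an absolute class, so its product with any relative class is zero. Also
\[
z_0=s'^*z=P-\HH .
\]
Indeed, the contribution of the collar to $s'^*z$ is the sum of the restrictions of $a$ to the lifts of $s'$, and each lift slides to infinity without crossing the wall.

By \eqref{eq: Whitney} we have $\kappa(\widehat L)=z_0xy+\kappa(z)$. Expand $\kappa(z)$ by the same formula. The term $\kappa(z_0+z_1x)$ is zero since $W\times S^1$ has dimension 7. The terms $\kappa(z_3y)$ and $z_0z_3y$ are products of $y$ with classes from $W$, so $\pi_!$ kills them. Finally $\kappa(z_4xy)=\ell(z_4)xy$ for a natural operation $\ell:\widetilde{KO}\to\widetilde{KSp}$. Every such operation takes real values, because $KSp(BO(m))$ is the completed group of quaternionic representations of $O(m)$ \cite{ASe} and all irreducible representations of $O(m)$ are of real type. Thus
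\[
\pi_!\kappa(\widehat L)=z_0+z_0z_4+\ell(z_4),\qquad\ell(z_4)\text{ real}.
\]
As an absolute class the left side is zero and $1+z_4$ is a unit. So $z_0$ is real as an absolute class, and therefore $z_0z_4$ is real as a relative class. By \eqref{eq: real}, $\int\kappa(\widehat L)=\int_Wz_0=i(W,L)$.
\end{proof}

\section{Instantons}

Fix a fiberwise Riemannian metric on $E$ and lift it to $E_n=\widetilde E/t^n$. An \emph{instanton of rank $r$} will mean an anti-self-dual $Sp(r)$ connection with $c_2=1$ on a fiber $X_n$ of $E_n$.

\subsection{The collar}
Since $\pi_1X_n=\ZZ$, the flat connections are the bundles $F_\rho$ with holonomy $\rho\in Sp(r)$. All of them are unobstructed, since $X_n\simeq S^1\times S^3$ has no second cohomology with any local coefficients. By Uhlenbeck's theorem, a divergent sequence of instantons has a subsequence which bubbles at one point and converges to some $F_\rho$ elsewhere. The bubble is the standard $Sp(1)$ instanton plus a trivial connection \cite{AHS}.

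Conversely, a point $x\in\widetilde E$ identifies the fiber of $F_\rho$ below it with $\HH^r=S_x^+\oplus\HH^{r-1}$. Splice a standard instanton with center $x$ and small scale $\lambda$ into the first summand. This gives a connection $A'$ which equals $F_\rho$ outside a small ball $D_x$. We use the gluing theorem of Taubes and Donaldson in the unobstructed case. See \cite{T1,T2}, \cite[Theorem 5.5]{D2} and \cite[Chapters 7, 8]{DK}, and also \cite{FL}. The constants in it are uniform since $E$ and $Sp(r)$ are compact.

\begin{thm}[Taubes, Donaldson]\label{thm: collar}
For $\lambda<\lambda_0$ there is a unique small $u\in\Omega^+(\ad)$ such that $A(x,\lambda,\rho)=A'+d_{A'}^*u$ is an instanton. These instantons have $H^2=0$. The construction identifies
\[
\big(E_n\times(0,\lambda_0)\times Sp(r)\big)/Sp(r-1)
\]
with an open subset of the moduli space with compact complement, where $Sp(r-1)$ acts on $\rho$ by conjugation. The corresponding map of based moduli spaces is an equivariant diffeomorphism. Thus the stabilizer of $A(x,\lambda,\rho)$ is $\{\pm1\}$ times the centralizer of $\rho$ in $Sp(r-1)$, and the derivative of the construction is a quasi-isomorphism from the tangent complex of the parameter space to the deformation complex.
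\end{thm}

The construction uses only the metric and cutoff functions of the distance to $x$. So it commutes with deck transformations, with adding a flat summand, and with taking direct images under $E_n\to E$.

\subsection{Cutting down}
From now on in this section $r=2$. We make three preparations.

First we define the position of a connection $A$ in the circle direction. Let $cs(u)$ be its Chern--Simons invariant on the level $\widetilde\theta=u$, lifted to $\RR$ so that differences are integrals of the Chern--Weil form. Then $cs(u+n)=cs(u)+1$ and $cs$ is determined up to an integer constant. Put
\[
\mu(A)=\frac n2+\int_0^n\Big(\frac un-cs(u)\Big)du\in\RR/n\ZZ .
\]
This is smooth and gauge invariant, and the deck transformation adds 1 to it. So the deck group acts freely on gauge equivalence classes. We divide by it, and $\mu$ becomes a map to $\RR/\ZZ$. Flat connections have integral $cs$ since $Sp(2)$ is connected. Hence $\mu(A(x,\lambda,\rho))\to\widetilde\theta(x)$ uniformly as $\lambda\to0$. We modify $\mu$ near the end of the collar so that equality holds there.

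Second, we remove the stabilizer $-1$. The Dirac operator coupled to a quaternionic connection is real, and its index here is $\pm1$. So $-1$ acts nontrivially on its determinant line. Tensor this line with a line bundle pulled back by $(p,\mu)$ so that it is trivial on the family $A(x,\lambda,\rho)$, $x\in E$. We consider connections together with an orientation of the resulting line.

Third, let $\Phi(A)$ be the holonomy around $\Gamma_n$ based at $\Gamma(\mu(A)-\frac14)$. Over the collar, the bundle on this circle is obtained from the trivial one by the clutching function $h(x)\oplus1$ followed by $\rho$. So it has a model connection with holonomy $\rho\cdot(h(x)\oplus1)$. The model is $Sp(1)$-equivariant. When $\rho$ is diagonal it is a direct sum whose second summand is the same as that of $A$. In computing $\Phi$ we interpolate linearly from $A|\Gamma_n$ to the model as $\lambda$ decreases, and we extend this change equivariantly to a neighborhood of the collar. Then:
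\begin{enumerate}
\item For small $\lambda$, $\Phi(A(x,\lambda,\rho))=\rho\cdot(h(x)\oplus1)$.
\item If an instanton is $L\oplus F$ with $F$ flat, then $\Phi$ is diagonal and its second entry is the holonomy of $F$.
\end{enumerate}

We study the equations
\begin{equation}\label{eq: ASD}
F_A^+=0,\qquad\Phi(A)=1 .
\end{equation}
Their virtual dimension, including the base $B$, is $12-10+1=3$. The same equations in rank one have virtual dimension $8-3+1=6$.

An instanton cannot reduce to $U(2)$, since $H^2(X_n)=0$ would make $c_2$ even. If it splits into two quaternionic lines then one of them is flat, and for a solution of \eqref{eq: ASD} that line is trivial by (2). So a solution either has trivial stabilizer or is $L\oplus\HH$, with stabilizer the group $G=Sp(1)$ acting on the second summand. By (1), the solutions with small $\lambda$ are those with $\rho=h(x)^{-1}\oplus1$. They are regular and reducible, and they form a collar on $E$.

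At a reducible solution, the linearized equations together with gauge fixing give a Fredholm operator which splits as
\[
\cT=\cT_0\oplus\cN\oplus\cT_{\ad}
\]
according to the trivial, fundamental and adjoint representations of $G$. Since holonomy detects $H^1(X_n)$, the operator $\cT_{\ad}$ is injective, and its cokernel is the space $\mathfrak g$ of constants in $\Omega^0\otimes\mathfrak g$. In other words, on a slice the adjoint part of the linearized equations is invertible. The \emph{normal operator}
\[
\cN=(\cD_L,d\Phi):\Omega^1(L)\to\Omega^0(L)\oplus\Omega^+(L)\oplus P
\]
is quaternionic of index zero. Here $P$ is the fiber of $L$ at the base point. This operator is invertible for small $\lambda$.

\subsection{The bifurcation surface}
We now make a small equivariant perturbation of \eqref{eq: ASD}, away from the end of the collar. The rest of the solution set is compact, so we can use finitely many finite rank perturbations supported in slices, and compactness is preserved. No new stabilizers appear. Indeed, a point of a slice with nontrivial stabilizer has no fundamental component, and then the equations force its adjoint component to vanish.

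We first make the reducible solutions regular among reducible connections. Cutting off the collar at a small value of $\lambda$, they form a compact 6-manifold $W$ with boundary $E$. We have the map $(p,\mu)$ on $W$ and the universal line bundle $L$ on $\cX_n$. On the boundary $L$ is obtained by splicing at $\Delta$ into the flat bundle with holonomy $h(x)^{-1}$, so it is $L_1^{(n)}$. Since $\Phi$ is close to $1$, the restriction of $L$ to $W\times\Gamma_n$ is pulled back from $W$.

Next we perturb the normal derivative to make the family $\cN$ generic. Quaternionic corank one has codimension 4 and higher corank has codimension at least 16. So $\cN$ is invertible except on a closed surface $J$ in the interior of $W$, where its kernel and cokernel are quaternionic lines. Finally we make the irreducible solutions regular.

\begin{thm}\label{thm: instanton}
There is a spin structure on $W$ for which $(W,L)$ is a filling of level $n$ and the index bundle $\Ind\cN\in KSp(W,\partial W)$ satisfies $\int_W\Ind\cN=0$.
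\end{thm}

\begin{proof}
Trivialize the kernel and cokernel of $\cN$ along $J$. This is possible since $J$ is a surface. Near $W-J$ there are no irreducible solutions. Near $J$, Kuranishi reduction leaves one $G$-equivariant equation $W\times\HH\to\HH$. Such an equation has the form
\[
\psi(w,|v|^2)\,v=0
\]
with $\psi$ smooth. Here $\psi(\cdot,0)$ is the finite dimensional reduction of $\cN$, so it cuts out $J$ transversely. Modulo $G$ we can take $v$ to be real and nonnegative. Thus the closure of the set of irreducible solutions is a compact 3-manifold $Z$ with boundary $J$. We have a continuous family of $Sp(2)$ connections, and of operators $\cT$, over $Y=W\cup_JZ$.

We claim that $\Ind\cT$ is spin. Let $\mathbb E$ be the universal bundle. Apart from $TB$ and the restriction of $\ad\mathbb E$ to the base point, which are spin, $\Ind\cT$ is the index bundle of $\cD$ coupled to $\ad\mathbb E$. It suffices to check $w_1=w_2=0$ on closed surfaces mapping to $Y$. Over a surface the total space has dimension 6, so $\mathbb E$ is pulled back from $S^4\subset BSp(2)$. Therefore $\ad\mathbb E$ is stably a multiple of the real bundle underlying $\mathbb E$. Coupling $\cD$ to $\mathbb E$ gives a quaternionic index bundle, which is spin. Coupling it to a trivial bundle gives copies of $H^1-H^0$, which is trivial. This proves the claim.

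Choose a spin structure on $\Ind\cT$. Over $W$ we have $\Ind\cT=TW+\Ind\cN-\mathfrak g$ with $\Ind\cN$ quaternionic, so we get a spin structure on $W$. We also get one on $Z$. Since $H^1(E;\ZZ_2)$ is pulled back by $(p,\mu)$, which is defined on all of $Y$, we can make the choice so that $\partial W=E$ has its given spin structure. Then $(W,L)$ is a filling.

Near $J$ the operator $\cT$ reduces to a map $TW\oplus\HH\to\HH\oplus\mathfrak g$. For small $v>0$ it sends the imaginary quaternions isomorphically onto $\mathfrak g$, and on $TW$ it is $v\,d\psi$. So the spin structure on $J=\partial Z$ is the one induced from $W$ by the normal framing $d\psi$. On the other hand $\Ind\cN$ is the difference class of $\psi(\cdot,0):\HH\to\HH$, which is the Thom class of $J$ for this same framing. Therefore $\int_W\Ind\cN$ is the Arf invariant of $\partial Z$, which is zero.
\end{proof}

\section{Comparing the covers}

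Let $(W_n,L_n)$ be the filling given by Theorem \ref{thm: instanton} and let $i_n$ be its index. We compare it with $i_1$ by joining $W_n$ and $W_1$ to make a closed manifold.

We need the linear form of Theorem \ref{thm: collar}. Let $A=A(x,\lambda,\rho)$ have rank $r$. Let $\Omega^\bullet(A)$ be the complex $\Omega^0\to\Omega^1\to\Omega^+$ with coefficients in the quaternionic bundle itself. Put $V=\HH^r$ and $V'=0\oplus\HH^{r-1}$. Let $C^0(F_\rho)$ be the space of sections of $F_\rho$ which are constant on $D_x$ with value in $V'$, and let $C^1(F_\rho)$ be the space of closed 1-forms vanishing on $D_x$. There are quasi-isomorphisms
\begin{equation}\label{eq: linear}
\big(V'\xrightarrow{\rho-1}V\big)\longleftarrow C^\bullet(F_\rho)\xrightarrow{\ \chi\ }\Omega^\bullet(A)
\end{equation}
depending continuously on the parameters. The first evaluates at $x$ and integrates around the generator. For the second, apply Theorem \ref{thm: collar} in rank $r+1$ at $\rho\oplus1$, and take the part of the derivative on which the last factor $Sp(1)$ acts by its fundamental representation.

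Explicitly, $\chi$ is the inclusion on $C^0$. On $C^1$, differentiating $A'+d_{A'}^*u$ gives
\[
\chi(a)=a+a\cdot u+d_{A'}^*\dot u,
\]
where $a\cdot u$ is a pointwise contraction and $\dot u$ is the unique self-dual form making $d_A^+\chi(a)=0$. So $\chi$ also commutes with adding trivial summands and with direct images.

\begin{prop}\label{prop: compare}
$i_n=i_1$.
\end{prop}

\begin{proof}
Cut off both moduli spaces at the same small scale $\lambda$ and form the closed spin manifold
\[
\widehat W=W_n\cup E\times I\cup(-W_1).
\]
It maps to $B$, so it parametrizes a family of copies of $X$. We put a family $A$ of $Sp(n)$ connections on these. Over $W_n$ take the direct image of $L_n$ under $X_n\to X$. Over $W_1$ take $L_1\oplus\HH^{n-1}$. On the two boundaries these are the glued instantons on $X$ with flat holonomies
\[
\Lambda\cdot(h(x)^{-1}\oplus1_{n-1})\qquad\text{and}\qquad h(x)^{-1}\oplus1_{n-1},
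\]
where $\Lambda$ is a cyclic permutation matrix. Over $E\times I$ we use the glued instantons given by a path from $\Lambda$ to $1$ in $Sp(n)$.

The operator $\cD$ has the symbol of the Dirac operator coupled to $S^+$, and $S^+=\HH$. Hence $\Ind\cD_A$ is $\HH$ tensored with the index bundle of a real Dirac operator. By \eqref{eq: real},
\[
\int_{\widehat W}(\Ind\cD_A-\HH)=0 .
\]
Over $E\times I$, \eqref{eq: linear} identifies $\Ind\cD_A$ with $V-V'=\HH$. So the integral is a sum $I_n+I_1$ of relative integrals over $W_n$ and $W_1$.

Over $W_n$ the operator $\cD_A$ is $\cD_{L_n}$. On the boundary its index bundle has two identifications with $\HH$: the one just used, and $d\Phi:H^1(L_n)\to P=\HH$. By naturality of $\chi$ under direct image and property (1) of $\Phi$, each is obtained from the rank one case of \eqref{eq: linear} by finite dimensional linear algebra depending only on $h(x)$. So they differ by a map $E\to Sp$ which factors through $h:E\to S^3$. This changes the relative integral by a multiple of the Arf invariant of the torus $\Gamma=B\times S^1$, which is zero since $B$ bounds. Using the second identification and Theorem \ref{thm: instanton} we get
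\[
I_n=\int_{W_n}\Ind\cN+\int_{W_n}(P-\HH)=i_n .
\]
Over $W_1$ there are also $n-1$ trivial summands. Their cohomology is $H^0=V'$ and $H^1=V'$ over all of $W_1$, compatibly with \eqref{eq: linear}. So they contribute nothing, and $I_1=i_1$ in the same way.
\end{proof}

\begin{thm}\label{thm: main}
Let $E\to B$ be a smooth bundle of closed $4$-manifolds which is fiber homotopy equivalent to $B\times S^1\times S^3$. Then $T_k(E)=0$ for all $k\neq0$. Consequently $T_k(f)=0$ for every diffeomorphism $f$ of $S^1\times D^3$ fixing the boundary.
\end{thm}

\begin{proof}
By Theorem \ref{thm: filling} and Proposition \ref{prop: compare}, the sum $\sum_{j\ge1}T_{nj}(E)$ is independent of $n$. It is zero for large $n$, so it is always zero. If some $T_k$ with $k>0$ were nonzero, taking $n$ to be the largest such $k$ would give a contradiction. For $k<0$, replace $t$ by $t^{-1}$. The last statement follows from \eqref{eq: closed}.
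\end{proof}

\section{Pseudoisotopies and homeomorphisms}

\subsection{Dimension 3}
Let $M$ be $\#^mS^1\times S^2$ with $m\ge1$, or $\Sigma\times S^1$ with $\Sigma$ a closed surface of positive genus. In the first case every homomorphism $\varphi:\pi_1M\to\ZZ$ will be called \emph{admissible}. In the second case we call $\varphi$ admissible if it sends the circle factor to $1$.

\begin{lem}\label{lem: admissible}
If $g\in\cC(M)$, $\varphi$ is admissible and $k\neq0$, then $\sum_{\varphi(c)=k}T_c(g)=0$.
\end{lem}

\begin{proof}
There is an aspherical 4-manifold $U$ in the interior of $S^1\times D^3$ with $\partial U=M$, such that the inclusion of $M$ induces $\varphi$. In the first case take a neighborhood of a graph. In the second take $S^1$ times a handlebody in $D^3$, and reparametrize its boundary using a map $\Sigma\to S^1$.

The top of $g$ is homotopic to the identity, hence isotopic to it \cite{L,W1}. Traces of isotopies are trivial in $\pi_0\cC(M)$, so we can assume that $g$ fixes both ends. Then $g$ defines a loop of maps $M\to U$, that is, an element of the center of $\pi_1U$. Every such element comes from a loop of rotations of $M$. Composing with the trace of such a loop, we can assume that the element is trivial.

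Insert $g$ in an outer collar $M\times I$ of $U$ to get a diffeomorphism $f$ of $S^1\times D^3$. Let $U_g$ be the mapping torus of $U\cup M\times I$. The mapping torus of $f$ is obtained from $U_g$ by attaching a constant family along a map $B\times M\to U_g$. This map is fiberwise homotopic to the inclusion of $B\times\partial U$. Lemma \ref{lem: formal} now gives
\[
T_k(f)=T_k(U_g,B\times U)=\sum_{\varphi(c)=k}T_c(g),
\]
and $T_k(f)=0$ by Theorem \ref{thm: main}.
\end{proof}

To separate the conjugacy classes we pass to finite covers.

\begin{lem}\label{lem: cover}
Let $Y$ be a finite graph or a closed hyperbolic surface, let $\alpha$ be a primitive closed geodesic, and let $l>0$. There are a finite cover $Y'$, a closed lift $\alpha'$ of $\alpha$ and a class $\omega\in H^1(Y';\ZZ)$ such that $\omega(\alpha')=1$ and $\omega$ vanishes on all closed geodesics of length at most $l$ other than the powers of $\alpha'$.
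\end{lem}

\begin{proof}
For a graph, take the cover with fundamental group $\langle\alpha\rangle$. The $l$-neighborhood of its core circle embeds in a finite cover. Let $\omega$ count the crossings of one edge of that circle.

For a surface, let $\nu$ be a high power of an element whose axis crosses that of $\alpha$. By ping-pong, $\langle\alpha,\nu\rangle$ is free, and its elements which are not conjugate into $\langle\alpha\rangle$ have length greater than $l$. The convex core of the corresponding cover is a one-holed torus in which $\alpha$ and $\nu$ cross once. Its $l$-neighborhood embeds in a finite cover by Scott's theorem \cite{Sc}. Let $\omega$ be intersection with $\nu$.

In both cases, a closed geodesic of length at most $l$ on which $\omega\neq0$ lies in the embedded neighborhood, so it is a power of $\alpha'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm A}]
The inclusions of a handlebody in its double and of $\Sigma\times I$ in $\Sigma\times S^1$ are injective on conjugacy classes. So we may assume that $M$ is as in Lemma \ref{lem: admissible}. By Corollary \ref{cor: detect} we must show that $T_c(g)=0$ for all $c\neq1$. Fix a deformation retraction computing these indices. Only finitely many classes contain fixed points.

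If $M$ is the 3-torus, choose an admissible $\varphi$ which takes distinct values on these classes and the identity, and apply Lemma \ref{lem: admissible}.

If $M=\#^mS^1\times S^2$, write $c=\alpha^k$ with $\alpha$ not a proper power. Apply Lemma \ref{lem: cover} with $l$ larger than the lengths of all classes which occur, and lift $g$ and the deformation retraction to the corresponding cover $M'$. This is again a connected sum of copies of $S^1\times S^2$. The fixed points upstairs on whose loops $\omega=k$ are those of class $\alpha'^k$. They project bijectively to the fixed points of class $c$, since $\pi_1M'$ contains the centralizer of $\alpha^k$. The index is local, so Lemma \ref{lem: admissible} for $M'$ gives $T_c(g)=0$.

If $M=\Sigma\times S^1$ with $\Sigma$ hyperbolic and $c=(\alpha^k,j)$ is not central, argue in the same way on $\Sigma'\times S^1$. Use $\varphi(\gamma,j')=b\,\omega(\gamma)+j'$ with $b$ large compared with the values of $|j'|$ which occur. Once the noncentral indices are known to vanish, Lemma \ref{lem: admissible} for the projection to $S^1$ shows that the central ones do too.
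\end{proof}

\subsection{The involution}
Let $V$ be $S^1\times D^3$ or $S^1\times S^3$. Let $F$ be a smooth or topological pseudoisotopy of $V$ with top $f$. Its dual is $\varepsilon F=(f\times id)^{-1}\circ\iota F\iota$, where $\iota$ reverses $I$. The mapping torus of $F$ has two ends, the constant family and the mapping torus of $f$. Its index relative to the first is $T_k(F)$. By additivity, its index relative to the second is $T_k(\varepsilon F)$. Therefore
\begin{equation}\label{eq: top}
T_k(f)=T_k(F)+T_k(\varepsilon F).
\end{equation}
On stable classes, $\varepsilon$ sends $\eta[t^j]$ to $\eta[t^{-j}]$. This is the duality formula of \cite[Part II, 4.4]{HW}, extended to topological pseudoisotopies of 4-manifolds in \cite[Theorem 1.4]{GN}.

\begin{proof}[Proof of Theorem \ref{thm B}]
If $F$ is smooth, the left side of \eqref{eq: top} is zero by Theorem \ref{thm: main}. By Corollary \ref{cor: detect}, $F$ and $\varepsilon F$ have the same framing obstruction. Since $\pi_2V=0$, this is the whole second obstruction.
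\end{proof}

\begin{proof}[Proof of Theorem \ref{thm C}]
Let $T=(T_k)_{k\neq0}$. It is a homomorphism by Lemma \ref{lem: formal} and it vanishes on diffeomorphisms by Theorem \ref{thm: main}. Galvin and Nonino define the obstructions of a topological pseudoisotopy by suspending it and then passing to the smooth category. They show that every value is realized on a compact 4-manifold with good fundamental group \cite[Theorem 1.2]{GN}. So for each $j>0$ there is a topological pseudoisotopy of $S^1\times D^3$ with stable class $\eta[t^j]$. By \eqref{eq: top}, its top $f_j$ has
\[
T(f_j)=T(\eta[t^j]+\eta[t^{-j}]).
\]
These elements are linearly independent by Corollary \ref{cor: detect}.

Suppose $T(f)\neq0$. By \eqref{eq: closed}, the mapping torus $E$ of its extension to $S^1\times S^3$ has some $T_k(E)\neq0$. This depends only on the topological bundle, by Lemma \ref{lem: T(E)}. Theorem \ref{thm: main} allows any smooth structure on the fiber, so (1) follows.

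For (2), recall that the diffeomorphisms of $S^1\times D^3$ fixing the boundary act transitively on isotopy classes of smooth properly embedded 3-balls with boundary $pt\times S^2$ \cite[\S3]{BG}. If $f(pt\times D^3)$ were isotopic to a smooth ball, then after an isotopy and composition with a diffeomorphism, $f$ would preserve $pt\times D^3$. The Alexander trick, applied to this ball and then to the complementary 4-ball, would make $f$ isotopic to the identity. This contradicts $T(f)\neq0$.
\end{proof}

Finally, we can regard $f_1$ as a topological pseudoisotopy of $S^1\times D^2$ and insert it along any loop $\gamma$ in a 3-manifold. This realizes the framing obstruction $\eta[\gamma]+\eta[\gamma^{-1}]$. So Theorem \ref{thm A} fails in the topological category for every manifold on its list which is not simply connected.

\end{document}
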